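\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\hhat}{\widehat h}
\newcommand{\Lb}{\overline L}
\newcommand{\Mb}{\overline M}
\newcommand{\Nb}{\overline N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\Md}{\mathrm M_d}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\genus}{genus}

\begin{document}

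\title[Quantitative dynamical Andr\'e--Oort]{A quantitative dynamical Andr\'e--Oort theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cV$ be a subvariety, of any dimension, of the moduli space of rational maps of degree $d$, defined by equations of degree at most $\delta$. We prove that the Zariski closure of the postcritically finite maps in $\cV$ is a union of special subvarieties, and that those of codimension $c$ have total degree $O(\delta^c(\log\delta)^{c(c-1)/2})$. In particular there are at most $\delta^{2d-2+o(1)}$ of them, and this exponent is optimal. The main step is a lower bound of Bogomolov type, with optimal dependence on $\delta$, for marked points in families over a base of any dimension. The method also gives a new proof of the dynamical Andr\'e--Oort conjecture.
\end{abstract}

\maketitle

\section{Introduction}

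Answering a question of Zannier, Baker and DeMarco \cite{BD1} determined when two complex numbers are both preperiodic under $z^d+\lambda$ for infinitely many $\lambda$. Ghioca, Hsia and Tucker \cite{GHT} studied this problem for families of rational maps and over a two-dimensional base, and conjectured that infinitely many such coincidences on a curve come from a dynamical relation. When the marked points are the critical points, the maps in question are the \emph{postcritically finite} (PCF) ones. The dynamical Andr\'e--Oort conjecture of \cite{BD2} predicts that they are Zariski dense in an irreducible subvariety $Z$ of the moduli space $\Md$ only if $Z$ is \emph{special}, that is, has at most $\dim Z$ independent critical orbits (see Section~\ref{statements}). It was proved for curves of polynomials by Favre and Gauthier \cite{FG}, for all curves by Ji and Xie \cite{JXcurves}, and very recently in every dimension by Ji and Xie \cite{JXDAO}.

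The PCF maps on a subvariety thus lie on finitely many special subvarieties, and one wants to know how many, and of what degree. For torsion points in tori, Beukers and Smyth \cite{BS} answered this for plane curves. In every dimension, Amoroso and Viada \cite{AV} found bounds that are optimal up to logarithms, and Mart\'inez \cite{Ma} removed the logarithms. These proofs use the group law together with Frobenius or Galois actions on torsion points, and $\Md$ has no such structure. DeMarco, Mavraki and Ye \cite{DMY} proved that in $\Md$ the number and degrees are bounded by some function of the degree of the subvariety, without estimating that function. We determine its growth up to logarithms.

Recall that $\Md$ is an affine variety of dimension $2d-2$. Fix a closed embedding of it in an affine space over $\Qbar$.

\begin{thm}\label{DAO}
There is a constant $C$, depending only on $d\ge2$ and the embedding, with the following property. Let $\cV\subset \Md(\C)$ be defined by complex polynomials of degree at most $\delta$, where $\delta\ge2$. Then every irreducible component of the Zariski closure of the PCF maps in $\cV$ is special, and the components of codimension $c$ in $\Md$ have total degree at most
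\[
C\,\delta^{c}(\log\delta)^{c(c-1)/2}.
\]
\end{thm}

\begin{cor}\label{count}
Let $\epsilon>0$. A subvariety of $\Md$ defined in degree $\delta$ has $O_{d,\epsilon}(\delta^{2d-2+\epsilon})$ maximal special subvarieties. If it contains no special curve, it contains $O_{d,\epsilon}(\delta^{2d-2+\epsilon})$ PCF maps.
\end{cor}

The exponent $2d-2$ cannot be lowered (Remark~\ref{optimal}). Both statements follow from Theorem~\ref{main}, which concerns arbitrary marked points. It says that on a non-special subvariety defined in degree $\delta$, the points whose suitably normalized height is at most $1/(C\delta)$ lie on a hypersurface section of degree $C\delta\log\delta$. We do not use the main theorems of \cite{JXcurves,JXDAO}, so we also obtain a new proof of the dynamical Andr\'e--Oort conjecture.

Here is an outline. We first prove a height gap for two unrelated marked points on a curve. It is uniform over all curves whose genus is at most a fixed multiple of the degrees of the marked points. Such a curve contains many univalent preimages of small discs. If the gap failed, the arithmetic Hodge index theorem would turn these preimages into local symmetries of equilibrium measures. A theorem of Ji and Xie \cite{JXrigid} makes such symmetries algebraic, and the product formula then gives a contradiction.

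Two further ideas take us to a variety $V$ of dimension $r$. We slice $V$ by fixing the $n$-th iterates of $r-1$ marked points. Although the slicing equations have degree about $d^n$, the ratio of genus to degree of a slice is only $O(\delta+n)$, so the gap for curves applies to it. The given small points do not lie on the slices, however. To transfer their smallness we use a determinant of monomials in the successive iterates of the marked points. These monomials interpolate as well as polynomials of degree $d^n$ do, while their height at a preperiodic parameter is $O(n)$.

Section~\ref{statements} states the general theorems and compares them with earlier work. Sections~\ref{notation} and~\ref{bundles} contain preliminaries. The gap for curves is proved in Section~\ref{curves}, the transfer in Sections~\ref{interpolation} and~\ref{fibres}, and the estimates for slices in Section~\ref{slices}. Section~\ref{conclusion} completes the proofs.

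\section{Statement of the main results}\label{statements}

Let $S\subset\bA^q$ be a closed subvariety over $\Qbar$, possibly reducible, of dimension at most $m$, with coordinates $s=(s_1,\dots,s_q)$. For $1\le i\le k$, let $f_i$ be a family of rational maps of degree $d\ge2$, given by two binary forms over $\Qbar[s]$ whose resultant has no zero on $S$. Let $a_i:S\to\bP^1$ be a marked point, given by two polynomials with no common zero on $S$. Put
\[
a_{i,l}(s)=f_{i,s}^l(a_i(s)),\qquad \hhat_i(s)=\hhat_{f_{i,s}}(a_i(s)),\qquad \hhat=\hhat_1+\dots+\hhat_k .
\]
A rational map is \emph{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to plus or minus a Chebyshev polynomial. We assume that for some $c_0>0$ and all $s\in S(\Qbar)$:
\begin{enumerate}
\item[(H1)] $h(s)\le c_0(1+\hhat(s))$, where $h$ is the Weil height;
\item[(H2)] none of the maps $f_{i,s}$ is exceptional.
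\end{enumerate}
Let $\Prep\subset S(\C)$ be the set of parameters at which all the $a_i$ are preperiodic.

Let $V\subset S$ be irreducible. We call $a_i$ and $a_j$ \emph{related on $V$} if the orbit of $(a_i,a_j)$ under $f_i\times f_j$ is not Zariski dense in $\bP^1\times\bP^1$ over the field $\Qbar(V)$. This is an equivalence relation on the marked points that are not preperiodic over $\Qbar(V)$ (Lemma~\ref{relations}). We call $V$ \emph{special} if there are at most $\dim V$ classes. For a subvariety of $\Md$ we apply this definition to the critical points of its geometric generic member. If $\dim V\ge1$, let $\kappa_i(V)$ be the canonical height of $a_i$ over $\Qbar(V)$, normalized so that $(s_1,\dots,s_q)$ has Weil height $1$ (see Section~\ref{notation}).

\begin{thm}\label{main}
There is a constant $C$, depending only on $S$, the $f_i$ and the $a_i$, with the following property. Let $\delta\ge2$, and let $V$ be an irreducible component, of dimension $r\ge1$, of a subset of $S$ defined over $\Qbar$ by polynomials of degree at most $\delta$. Let $(a_i)_{i\in J}$ be $r+1$ marked points that are pairwise unrelated on $V$, and put $\kappa=\min_{i\in J}\kappa_i(V)$. Then
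\[
\Bigl\{s\in V(\Qbar):\ \hhat(s)\le\frac{\kappa}{C\delta}\Bigr\}
\]
lies on a hypersurface of degree at most $C\delta\log\delta$ that does not contain $V$.
\end{thm}

\begin{thm}\label{degrees}
There is a constant $C$, depending on the same data, with the following property. Let $\cV\subset S(\C)$ be defined by complex polynomials of degree at most $\delta$, where $\delta\ge2$. Then the components of the Zariski closure of $\Prep\cap\cV$ are special, and those of dimension $m-c$ have total degree at most $C\delta^c(\log\delta)^{c(c-1)/2}$.
\end{thm}

\begin{remarks}
(1) For critical points, (H1) is a theorem of Ingram \cite{In}. By \cite[Theorem~4.1]{CS} it also holds for a product of one-parameter families, each with a marked point of positive canonical height. The families of \cite[Theorem~1.1]{GHT} are of this kind.

(2) Dividing by the canonical height over the function field is the normalization used in \cite{GHT}. The order $1/\delta$ is optimal (Remark~\ref{optimalgap}). Theorem~\ref{main} is a dynamical counterpart of the lower bounds of Amoroso--David \cite{AD} and Amoroso--Viada \cite{AV}.

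(3) The constants come from a compactness argument and are not explicit. We do not know whether the logarithms in Theorem~\ref{degrees} are needed.
\end{remarks}

We now compare our method with earlier ones. Ji and Xie \cite{JXDAO} prove the qualitative form of Theorem~\ref{main}, and they also treat families that fail (H1), which we do not. They use equidistribution, relative ergodic theory and transversality on a fixed variety. We share with them the use of local rigidity followed by a Diophantine inequality. Bounds that are uniform in the maps, for subvarieties of $(\bP^1)^N$ of bounded degree, are due to Ji--Yap \cite{JY} and DeMarco--Mavraki \cite{DM}.

Counting univalent preimages by the Riemann--Hurwitz formula is standard in the theory of laminar currents \cite{Du}. That theory was applied to marked points in \cite{DGV} and to curves of small height in \cite{JXgenus}. The use of the Hodge index theorem to compare canonical measures follows Yuan and Zhang \cite{YZ}. Corollary~\ref{cutting} and Lemma~\ref{reduced} are versions of results of Chardin and Philippon \cite{CP}. The passage from Theorem~\ref{main} to Theorem~\ref{degrees} follows \cite{AV}.

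\section{Notation and preliminaries}\label{notation}

Varieties are over $\Qbar\subset\C$. The degree of a closed set is the sum of the degrees of its components. Except in Sections~\ref{bundles} and~\ref{curves}, constants, including those implied by $\ll$, $\asymp$ and $O(\cdot)$, depend only on $S$, the $f_i$ and the $a_i$. A \emph{general} point is one outside a proper Zariski closed set, which may depend on all earlier choices.

Let $Y\subset S$ be irreducible of dimension $\rho\ge1$, and let $\phi$ be a finite family in $\Qbar(Y)$. Choose a projective model of $Y$ on which $[1:\phi]$ and $[1:s]$ are morphisms, and let $L$ and $H$ be the pull-backs of the hyperplane classes. Then
\[
h_Y(\phi)=L\cdot H^{\rho-1}/\deg Y
\]
is a Weil height on $\Qbar(Y)$, and $\kappa_i(Y)=\lim d^{-l}h_Y(a_{i,l})$. For a map $f$ of degree $d$ one has $\hhat_f=h+O_d(1+h(f))$ over $\Qbar$, and $\hhat_f=h+O_d(h(f))$ over a function field; see \cite[Chapters 2 and 3]{Si}. Hence
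\begin{equation}\label{compare}
h(a_{i,l}(s))=d^l\hhat_i(s)+O(1+h(s)),\qquad h_Y(a_{i,l})=d^l\kappa_i(Y)+O(1).
\end{equation}
The map $a_{i,l}$ is given by polynomials of degree $O(d^l)$, so $\kappa_i(Y)\ll1$.

\begin{lemma}\label{span}
If $\phi$ contains $1,s_1,\dots,s_q$, then its linear span has dimension at most $h_Y(\phi)^\rho\deg Y+\rho$.
\end{lemma}

\begin{proof}
If the span has dimension $M$, then $\phi$ maps $Y$ birationally onto a nondegenerate subvariety of $\bP^{M-1}$ of degree $L^\rho$. So $M-\rho\le L^\rho$. The Khovanskii--Teissier inequality gives $L^\rho\le h_Y(\phi)^\rho\deg Y$.
\end{proof}

\begin{lemma}\label{nondeg}
For every $n$ larger than a constant, there is a set $I$ of $\rho$ indices such that $(a_{i,n})_{i\in I}:Y\to(\bP^1)^\rho$ is dominant of degree $\gg d^{n\rho}\deg Y$. No $a_i$ with $i\in I$ is preperiodic on $Y$.
\end{lemma}

\begin{proof}
By (H1) and \cite[Theorem 4.1]{CS}, every irreducible curve $Z\subset S$ satisfies $\sum_i\kappa_i(Z)\ge1/c_0$. Hence $\sum_ih_Z(a_{i,n})\gg d^n$. On a model of $Y$ on which each $a_{i,n}$ is a morphism, let $A_i$ be the class of its fibres, and put $A=\sum A_i$. Intersecting general members of base point free systems, we represent $A^jH^{\rho-1-j}$ by a sum of curves that meet the open set where the model is isomorphic to $Y$. Therefore $A^{j+1}H^{\rho-1-j}\gg d^nA^jH^{\rho-j}$, and $A^\rho\gg d^{n\rho}\deg Y$. Since $A_i^2=0$, some product $\prod_{i\in I}A_i$ is $\gg d^{n\rho}\deg Y$. For $i\in I$ this product is $\ll d^{n(\rho-1)}A_iH^{\rho-1}$. Thus $h_Y(a_{i,n})\gg d^n$, and $\kappa_i(Y)>0$ by \eqref{compare}.
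\end{proof}

Let $\cY_\ell\subset\Rat_d^2\times(\bP^1)^2$ be the set of $(f,g,x,y)$ such that a nonzero form of bidegree $(\ell,\ell)$ vanishes on the orbit of $(x,y)$ under $f\times g$. This is a rank condition, so $\cY_\ell$ is Zariski closed and defined over $\Q$. It increases with $\ell$. The points $a_i,a_j$ are related on $V$ exactly when $(f_i,f_j,a_i,a_j)$ maps $V$ into some $\cY_\ell$. In particular, relations persist on subvarieties. Also, $a_i,a_j$ are related if and only if $a_{i,l},a_{j,l'}$ are, because $f_i^l\times f_j^{l'}$ is finite and commutes with $f_i\times f_j$.

\begin{lemma}\label{relations}
Being related on $V$ is an equivalence relation on the marked points that are not preperiodic on $V$. On a dense open subset of $V$, equivalent points are preperiodic at the same parameters. If $V$ is special, then $\Prep\cap V$ is Zariski dense in $V$.
\end{lemma}

\begin{proof}
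For a related pair of non-preperiodic points, each vertical or horizontal line contains at most one point of the orbit. So both projections of the orbit closure are finite. Composing such correspondences gives transitivity, and spreading them out gives the second assertion.

For the third we use induction on $\dim V$, the case of a point being trivial. Let $U\subset V$ be a dense open set on which the second assertion holds, and let $Z\subset V$ be an irreducible curve meeting $U$. Some $\kappa_i(Z)$ is positive, so $a_i$ is preperiodic at infinitely many points of $Z$; see \cite{De}, the isotrivial case being clear. Choose one in $U$. It lies on a component $V'$ of a hypersurface $a_{i,l}=a_{i,l'}$ of $V$. The whole class of $a_i$ is preperiodic on $V'$, so $V'$ is special. By induction, $\Prep$ meets $V'\cap U$.
\end{proof}

The exceptional maps are PCF, and they form a closed subset of $\Md$ of dimension at most one, defined over $\Q$; see \cite{Mi}. We write $J_f$ and $\mu_f$ for the Julia set and the equilibrium measure of $f$. We need the following case of \cite[Theorem~1.7]{JXrigid}, which extends a theorem of Dujardin, Favre and Gauthier \cite{DFG}.

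\begin{thm}[Ji--Xie]\label{rigid}
Let $f,g\in\Rat_d(\C)$ be non-exceptional, let $D\subset\bP^1(\C)$ be a disc meeting $J_f$, and let $\sigma:D\to\bP^1(\C)$ be holomorphic, with $\sigma^*\mu_g=c\mu_f|_D$ for some $c>0$. Then the graph of $\sigma$ lies on an algebraic curve that is preperiodic under $f\times g$.
\end{thm}

The statement in \cite{JXrigid} is for injective $\sigma$, and gives preperiodicity under some $f^a\times g^b$. One applies it on a small disc centred at a point of $J_f$ where $\sigma'\ne0$. Comparing degrees on a periodic image of the curve gives $a=b$.

\section{Heights and metrized line bundles}\label{bundles}

Let $X$ be a smooth, geometrically connected projective curve over a number field $K$. Let $X_\infty$ be the disjoint union of its Riemann surfaces over all embeddings $K\to\C$. We write $\omega$ for the Fubini--Study form, normalized so that a line has area $1$. For $\phi:X\to\bP^N$, let $\Lb_\phi$ be the pull-back of $\mathcal O(1)$, with the Fubini--Study metrics at infinite places and the standard metrics at finite places. Intersection numbers are divided by $[K:\Q]$.

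\begin{lemma}\label{arakelov}
Let $\Mb$ be a sum of such bundles, of positive degree.
\begin{enumerate}
\item[(a)] If $G$ is a nonzero section of $M$ of norm at most $1$ at all finite places, then $-\int_{X_\infty}\log\|G\|\,\phi^*\omega\le[K:\Q]\,\Lb_\phi\cdot\Mb$. All products $\Lb_\phi\cdot\Lb_\psi$ are nonnegative.
\item[(b)] If infinitely many points have $\Mb$-height at most $e$, then $\Mb^2\le2e\deg M$.
\item[(c)] If $\Nb$ is a rational combination of such bundles of degree zero, and $\varphi$ is a smooth real function on $X_\infty$, then, with an absolute implied constant,
\[
\Bigl(\int_{X_\infty}\varphi\,c_1(\Nb)\Bigr)^2\ll[K:\Q]\,(-\Nb^2)\int_{X_\infty}d\varphi\wedge d^c\varphi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the difference of the two sides is a multiple of the $\Lb_\phi$-height of the divisor of $G$, which is nonnegative. Taking a coordinate for $G$ gives the second assertion. Part (b) is Zhang's inequality \cite[Theorem~1.10]{Zh}. In (c) we may average $\varphi$ under complex conjugation. Multiply the metric of $\Nb$ by $e^{-t\varphi}$. By the Hodge index theorem of Faltings and Hriljac \cite{Fa,YZ}, the self-intersection is at most $0$ for all real $t$. It is a quadratic polynomial in $t$, and (c) says that its discriminant is at most $0$.
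\end{proof}

\section{Small points on curves of small genus}\label{curves}

Let $P=\bP^{2d+1}\times\bP^{2d+1}\supset\Rat_d^2$, with its Segre embedding.

\begin{thm}\label{curvegap}
For every $B\ge1$ there are $\epsilon>0$ and $\ell\ge1$, depending only on $B$ and $d$, with the following property. Let $X$ be a smooth irreducible projective curve over $\Qbar$. Let $\Phi=(f,g):X\to P$ be a morphism whose general value is a pair of non-exceptional maps of degree $d$, and let $a,b:X\to\bP^1$. Suppose that for some $\Delta>0$,
\[
\Delta\le\deg a,\ \deg b\le B\Delta,\qquad \genus(X)\le B\Delta,\qquad \deg\Phi\le\epsilon\Delta .
\]
Suppose also that infinitely many $t\in X(\Qbar)$ satisfy
\[
h(\Phi(t))\le B,\qquad \hhat_{f_t}(a(t))\le\epsilon,\qquad \hhat_{g_t}(b(t))\le\epsilon .
\]
Then $(\Phi,a,b)$ maps the generic point of $X$ into $\cY_\ell$.
\end{thm}

\begin{proof}
Suppose not. For each $j$, take a counterexample with $\epsilon=1/j$ and $\ell=j$, defined over a number field $K$. We usually omit the index $j$. Put $\Lambda=[K:\Q]\Delta$. Implied constants depend only on $B$ and $d$ unless indicated. After passing to a subsequence, $\Delta/\deg a\to\alpha>0$ and $\Delta/\deg b\to\beta>0$, and the measures
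\[
\lambda_j=\Lambda^{-1}(\Phi,a,b)_*(a^*\omega|_{X_\infty})
\]
converge weakly to a measure $\lambda$ on $W=(P\times\bP^1\times\bP^1)(\C)$, of mass between $1$ and $B$.

\emph{Step 1: intersection numbers.} Fix $l\ge0$, and put $x=f^l(a)$ and $y=g^l(b)$. As $j\to\infty$ we have $\deg x=d^l\deg a+o(\Delta)$, and likewise for $y$. For large $j$, the given points $t$ have height $O(1)$ for $\Mb=\Lb_x+\Lb_y+\Lb_\Phi$. Lemma~\ref{arakelov}(b) gives
\begin{equation}\label{selfint}
\Mb^2\ll d^l\Delta ,
\end{equation}
and the same bound holds for the product of any two of the three summands. Put $\Nb=\Delta(\Lb_x/\deg x-\Lb_y/\deg y)$. Dropping the nonnegative terms $\Lb_x^2$ and $\Lb_y^2$, we get $-\Nb^2\ll d^{-l}\Delta$. Hence, for large $j$ and all $\varphi$,
\begin{equation}\label{hodge}
\Bigl(\int\varphi\,c_1(\Nb)\Bigr)^2\ll d^{-l}\Lambda\int d\varphi\wedge d^c\varphi .
\end{equation}

\emph{Step 2: the measure $\lambda$.} Let $W_\ell\subset W$ be the union of $\cY_\ell$ and the locus where $f$ or $g$ is degenerate or exceptional. It is defined by finitely many forms with integer coefficients, of equal degree in the four factors. It does not contain the $j$-th curve if $j\ge\ell$. So one of these forms $G$ is nonzero on infinitely many of the curves. For those $j$, Lemma~\ref{arakelov}(a) and \eqref{selfint} with $l=0$ bound $-\int\log\|G\|\,d\lambda_j$ from above. By lower semicontinuity $-\int\log\|G\|\,d\lambda<\infty$. Therefore
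\begin{equation}\label{nomass}
\lambda(W_\ell)=0\quad\text{for all }\ell .
\end{equation}

For a smooth function $\chi$ on $P$ and a smooth $1$-form $\theta$ on $\bP^1$, Stokes' theorem and the Cauchy--Schwarz inequality give
\[
\Bigl|\int(\chi\circ\Phi)\,a^*d\theta\Bigr|\ll_{\chi,\theta}\Bigl(\int\Phi^*\omega\int a^*\omega\Bigr)^{1/2}=o(\Lambda).
\]
Every $2$-form of integral zero on $\bP^1$ is exact. So the projection of $\lambda$ to the first two factors is a product $\nu\otimes\omega$. The measure $\nu$ is nonzero, and by \eqref{nomass} it is carried by $\Rat_d^2(\C)$.

\emph{Step 3: univalent preimages.} Fix a round open disc $D\subset\bP^1(\C)$. Call a component $U$ of $a^{-1}(D)\subset X_\infty$ \emph{good} if $a:U\to D$ has degree one and $\int_U(\Phi^*\omega+b^*\omega)\le1/2$. Let $e_j(D)$ be the sum of the degrees of the other components.

Let $\cK$ be the space of holomorphic maps $(\phi,\sigma):D\to P\times\bP^1$ of area at most $1/2$. It is compact. Otherwise Zalcman's lemma would give a nonconstant entire curve of area at most $1/2$, which would extend to a rational curve, whose area is at least $1$. Each good component defines the element $(\Phi,b)\circ(a|_U)^{-1}$ of $\cK$. Let $\pi_j$ be $\Lambda^{-1}$ times the sum of the Dirac masses at these elements. Its mass is at most $B$. Take a subsequence along which $e_j(D)/\Lambda$ tends to its lower limit and $\pi_j$ converges to a measure $\pi$.

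Area is lower semicontinuous and $\int\Phi^*\omega=o(\Lambda)$, so $\phi$ is constant $\pi$-almost everywhere. The part of $\lambda_j$ that comes from good components converges to
\begin{equation}\label{goodpart}
\lambda'=\int_\cK(\phi,\mathrm{id},\sigma)_*(\omega|_D)\,d\pi ,
\end{equation}
and $\lambda'\le\lambda$. By \eqref{nomass}, for $\pi$-almost every $(\phi,\sigma)$ the constant $\phi=(f,g)$ is a pair of non-exceptional maps of degree $d$, and the graph of $\sigma$ lies on no preperiodic curve of $f\times g$.

\emph{Step 4: the limits preserve equilibrium measures.} Let $\psi$ be a smooth real function with compact support in $D$. On the open subset of $\cK$ where $\phi(\operatorname{supp}\psi)\subset\Rat_d^2$, write $\phi(z)=(f_z,g_z)$ and define the continuous function
\[
\Theta_l(\phi,\sigma)=d^{-l}\int_D\psi\,\Bigl(\alpha\,\bigl[z\mapsto f_z^l(z)\bigr]^*\omega-\beta\,\bigl[z\mapsto g_z^l(\sigma(z))\bigr]^*\omega\Bigr).
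\]
Extend it by zero, so that $|\Theta_l|$ is lower semicontinuous. Apply \eqref{hodge} to the function $\varphi$ that equals $\pm\psi\circ a$ on each good component and vanishes elsewhere. Choose the signs so that every component contributes a nonnegative amount to $\int\varphi\,c_1(\Nb)$. By conformal invariance, $\int d\varphi\wedge d^c\varphi\ll_\psi\Lambda$. We obtain
\[
\int|\Theta_l|\,d\pi\le\liminf_j\int|\Theta_l|\,d\pi_j\ll_\psi d^{-l/2}.
\]
If $\phi=(f,g)$ is constant, then $\Theta_l$ tends to $\int\psi\,(\alpha\mu_f-\beta\sigma^*\mu_g)$ as $l\to\infty$, because the potentials converge uniformly. Here $\sigma^*\mu_g=0$ if $\sigma$ is constant. Apply Fatou's lemma for a countable dense set of functions $\psi$. It follows that $\alpha\mu_f=\beta\sigma^*\mu_g$ on $D$, for $\pi$-almost every $(\phi,\sigma)$. By Theorem~\ref{rigid} and Step 3, $J_f\cap D$ is empty $\pi$-almost everywhere.

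\emph{Step 5: conclusion.} Let $O_D=\{(f,g)\in\Rat_d^2(\C):J_f\cap D\ne\emptyset\}$. By Step 4, the measure \eqref{goodpart} vanishes on $O_D\times D\times\bP^1$. This set has $\lambda$-measure $\nu(O_D)\omega(D)$, and the components that are not good contribute mass $\omega(D)e_j(D)/\Lambda$ to $\lambda_j$. Hence
\[
\nu(O_D)\le\liminf_j e_j(D)/\Lambda .
\]
Cover $\bP^1(\C)$ by finitely many discs of a small radius, with overlap bounded by an absolute constant. A component of degree $e\ge2$ contains at least $e-1\ge e/2$ critical points of $a$, counted with multiplicity. By Riemann--Hurwitz and the bound on the genus, $a$ has $O(\Lambda)$ critical points on $X_\infty$. The total area of $(\Phi,b)$ is also $O(\Lambda)$. So $\sum_De_j(D)\ll\Lambda$, and
\[
\int\#\{D:J_f\cap D\ne\emptyset\}\,d\nu(f,g)\ll1,
\]
independently of the radius. Julia sets are infinite, so the integrand tends to infinity everywhere as the radius tends to zero. This contradicts Fatou's lemma.
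\end{proof}

\section{Interpolation along the orbits}\label{interpolation}

From now on $V$, $r$ and $\delta$ are as in Theorem~\ref{main}. We assume, as we may, that $\delta$ and $n$ exceed suitable constants. We begin with a classical construction of B\'ezout type.

\begin{lemma}\label{bezout}
Divide the variables $w=(w_1,\dots,w_M)$ into blocks, and let $P_1,\dots,P_M\in\Qbar[w]$. Let $\cP$ be the space of polynomials whose degree in each block is at most the sum of the degrees of the $P_\alpha$ in that block. For each isolated common zero $p$ of the $P_\alpha$ there is $R_p\in\cP$ such that:
\begin{enumerate}
\item[(a)] $R_p(p)=1$, and $R_p$ vanishes at all other common zeros;
\item[(b)] $R_p\in(w_1-t)\cP+\sum_\alpha P_\alpha\cP$ for every $t\ne w_1(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Changing one variable at a time, write
\[
P_\alpha(w)-P_\alpha(w')=\sum_\beta G_{\alpha\beta}(w,w')(w_\beta-w'_\beta).
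\]
The degree of $G_{\alpha\beta}$ in each block of $w$ is at most that of $P_\alpha$. So all minors of $G$ lie in $\cP\otimes\Qbar[w']$. If $G^*$ is the adjugate matrix, then
\begin{equation}\label{cramer}
(w_\beta-w'_\beta)\det G=\sum_\alpha G^*_{\beta\alpha}\,(P_\alpha(w)-P_\alpha(w')).
\end{equation}
Let $\Res$ be the Grothendieck residue at $p$ in the variables $w'$. It is a linear form on $\mathcal O_p/(P_1,\dots,P_M)$. Put $R_p=\Res(\det G)\in\cP$. Since $P(w')=G(p,w')(w'-p)$, the transformation law \cite[Chapter 5]{GH} gives $R_p(p)=1$. If $w$ is another common zero, then some $w_\beta-w'_\beta$ is a unit of $\mathcal O_p$, and \eqref{cramer} gives $R_p(w)=0$. For (b), take $\beta=1$, divide \eqref{cramer} by the unit $w_1'-t$, and apply $\Res$. The left side becomes $(w_1-t)\Res(\det G/(w_1'-t))-R_p$.
\end{proof}

Put $z_{i,l}=a_{i,l}$, unless $a_{i,l}$ is identically $\infty$ on $V$, in which case put $z_{i,l}=1/a_{i,l}$. Let $S_n\subset S$ be the open set where all $z_{i,l}$ with $0\le l\le n$ are finite. It meets $V$. We also regard the $z_{i,l}$ as variables, and so embed $S_n$ in $\bA^{q+k(n+1)}$. Let $E(n,e)$ be the space of polynomials of degree at most $e(n+1)$ in $s$ and at most $e$ in each $z_{i,l}$. On any irreducible $Y\supset V$, the family of its monomials has height $h_Y\ll ed^n$.

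Each $z_{i,l}$ satisfies a \emph{recursion equation} $z_{i,l}Q-Q'=0$. Here $Q$ and $Q'$ have bounded degree in $s$ and degree at most $d$ in $z_{i,l-1}$, and involve only $s$ if $l=0$. Since $Q$ has no zero on $S_n$, near $S_n$ these $k(n+1)$ equations define a graph over an open subset of $\bA^q$.

Let $e$ be at least the degree of a fixed set of equations of $S$. We say that an irreducible $Y$ with $V\subset Y\subset S$ is \emph{$(n,e)$-defined} if $Y\cap S_n$ is a component of the zero set in $S_n$ of a subset of $E(n,e)$. Let $\rho=\dim Y$, take $I$ as in Lemma~\ref{nondeg}, and write $x=(x_1,\dots,x_\rho)=(z_{i,n})_{i\in I}$. For $\zeta\in\bA^\rho$, consider the square system
\begin{equation}\label{system}
\begin{cases}
\text{the recursion equations,}\\
\text{$q-\rho$ general elements of $E(n,e)$ that vanish on $Y$,}\\
x_1-\zeta_1,\ \dots,\ x_\rho-\zeta_\rho .
\end{cases}
\end{equation}
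The closure of $Y\cap S_n$ is a component of the zero set of the first two lines. For general $\zeta$, the fibre of $x|_Y$ over $\zeta$ consists of $\deg(x|_Y)$ points, which lie in $S_n$ and on no other component. They are therefore isolated zeros of \eqref{system}. Take as blocks $s$ and the single variables $z_{i,l}$. Each $z_{i,l}$ occurs in at most two recursion equations, so $\cP\subset E(n,c_1e)$ for a constant integer $c_1\ge1$. Lemmas~\ref{bezout}(a) and~\ref{nondeg} now give
\begin{equation}\label{lower}
\dim E(n,c_1e)|_Y\gg d^{n\rho}\deg Y .
\end{equation}

\begin{prop}\label{defined}
There are constants $e$ and $c_2$ such that, if $d^n\ge c_2\delta$, then $V$ is $(n,e)$-defined and $\dim E(n,e)|_V\gg d^{nr}\deg V$.
\end{prop}

\begin{proof}
Let $Z_e$ be the closure of the zero set in $S_n$ of all elements of $E(n,e)$ that vanish on $V$. Suppose that $Y\ne V$ is a component of $Z_e$ containing $V$, and let $\rho=\dim Y$. Some polynomial of degree at most $\delta$ vanishes on $V$ and not on $Y$. So $V$ lies in an irreducible $Y'\subset Y$ of dimension $\rho-1$ and degree at most $\delta\deg Y$. By Lemma~\ref{span},
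\[
\dim E(n,c_1e)|_V\le\dim E(n,c_1e)|_{Y'}\ll(ed^n)^{\rho-1}\delta\deg Y .
\]
If $d^n/\delta$ is large in terms of $e$, comparison with \eqref{lower} gives an element of $E(n,c_1e)$ that vanishes on $V$ and not on $Y$. So replacing $e$ by $c_1e$ lowers the largest dimension of a component of $Z_e$ containing $V$, unless $V$ is already a component. After at most $m$ steps it is one. One more replacement gives the dimension bound, by \eqref{lower}.
\end{proof}

By a \emph{divisor} of $V$ we mean a closed subset of pure dimension $r-1$, possibly empty.

\begin{cor}\label{cutting}
If $T\ge\delta$, then a divisor of $V$ of degree at most $T\deg V$ lies on a hypersurface of degree $O(T)$ that does not contain $V$.
\end{cor}

\begin{proof}
Clear denominators in $E(n,e)|_V$. We see that the polynomials of some degree $O(d^n)$ span a space of dimension $\gg d^{nr}\deg V$ on $V$. On the divisor they span a space of dimension $\ll d^{n(r-1)}T\deg V$, by Lemma~\ref{span} if $r>1$ and trivially if $r=1$. Take $d^n$ to be about a large constant times $T$.
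\end{proof}

\section{Heights in the fibres of the iterates}\label{fibres}

Assume that $d^n\ge c_2\delta$. Let $x=(a_{i,n})_{i\in I}:V\to(\bP^1)^r$ be given by Lemma~\ref{nondeg}.

\begin{prop}\label{transfer}
There are constants $\eta\in(0,1)$ and $c_3$ with the following property. Let $u:V\to\bP^1$ be a morphism, not identically $\infty$, with $h_V(u)\le\eta d^n$. Let $\Sigma\subset V(\Qbar)$ lie in no divisor of degree at most $c_3d^n\deg V$. Suppose that $\beta\ge n$ and that
\[
n\,h(s)+\sum_{i}\sum_{l\le n}h(z_{i,l}(s))+h(u(s))\le\beta\qquad\text{for all }s\in\Sigma .
\]
Then for general $\zeta$ whose coordinates are roots of unity,
\[
\sum_{p\in x^{-1}(\zeta)}h(u(p))\ll\beta\deg x .
\]
\end{prop}

\begin{proof}
We first find an equation of bounded degree for $u$. Let $\eta=1/j_0$, where $j_0$ is an integer. Multiply a basis of $E(n,e)|_V$ by $1,u,\dots,u^{j_0}$. This gives $\gg j_0d^{nr}\deg V$ functions. By Lemma~\ref{span} their span has dimension $\ll d^{nr}\deg V$, with a constant independent of $j_0$. For a large constant $j_0$ they are therefore dependent. So $\sum_{j\le j_0}Q_ju^j=0$ on $V$, where the $Q_j\in E(n,e)$ do not all vanish on $V$.

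Add the variable $u$ and this equation to the system \eqref{system} for $V$. For general $\zeta$, the points of $\Gamma=x^{-1}(\zeta)$ are still isolated zeros. Let $\cM$ be the set of monomials of degree at most $e'(n+1)$ in $s$, and at most $e'$ in $u$ and in each $z_{i,l}$. We choose the constant $e'$ so that their span contains the space $\cP$ of the new system. Define $\cM'$ in the same way with $e'+1$. Let $E\subset E'$ be the spans of $\cM$ and $\cM'$ in $\Qbar(V)$. Since $h_V(\cM')\ll d^n$, Lemma~\ref{span} gives
\[
M:=\dim E'\ll d^{nr}\deg V\ll\deg x .
\]
Also $\log M\ll n$, because $\deg V\le\delta^q$.

The poles of $u$ and of the $z_{i,l}$, together with the zeros of any one nonzero element of $E'$, lie in a divisor of degree $O(d^n\deg V)$. If $c_3$ is large, this divisor does not contain $\Sigma$. Hence there are $p_1,\dots,p_M\in\Sigma$, at which all our monomials are finite, such that evaluation at these points identifies $E'$ with $\Qbar^M$. Consider the linear maps
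\[
\Psi_t:E^{r+1}\to E',\qquad(Q_0,\dots,Q_r)\mapsto(u-t)Q_0+\sum_{i=1}^r(x_i-\zeta_i)Q_i .
\]
Represent $\Psi_t$ by the matrix whose rows correspond to the $p_\nu$ and whose columns correspond to $r+1$ copies of $\cM$. Let $\varrho$ be its rank over $\Qbar(t)$, and let $F(t)$ be a nonzero minor of size $\varrho$.

We claim that $\prod_{p\in\Gamma}(t-u(p))$ divides $F$. Fix $t_0$, and let $\Gamma_0=\{p\in\Gamma:u(p)=t_0\}$. Apply Lemma~\ref{bezout} with $w_1=u$, and restrict to $V$. By part (b), the functions $R_p$ with $p\in\Gamma_0$ lie in the image of $\Psi_t$ for all $t\ne t_0$. If we append them to the matrix as columns, its rank is thus at most $\varrho$ for $t\ne t_0$, and hence also for $t=t_0$. But the image of $\Psi_{t_0}$ vanishes on $\Gamma_0$, so by part (a) these $R_p$ are independent modulo that image. Therefore $\Psi_{t_0}$ has rank at most $\varrho-\#\Gamma_0$. It follows that $F$ vanishes to order at least $\#\Gamma_0$ at $t_0$, which proves the claim.

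Each entry in the row of $p_\nu$ has the form $\mathfrak m_1(p_\nu)-t\,\mathfrak m_2(p_\nu)$ or $\mathfrak m_1(p_\nu)-\zeta_i\mathfrak m_2(p_\nu)$, with $\mathfrak m_1,\mathfrak m_2\in\cM'$. So at each place $v$ of a number field of definition,
\[
\sup_{|t|_v=1}|F(t)|_v\le\gamma_v\prod_{\nu=1}^M\max_{\mathfrak m\in\cM'}|\mathfrak m(p_\nu)|_v ,
\]
where $\gamma_v=(2M)^M$ if $v$ is archimedean and $\gamma_v=1$ otherwise. By Jensen's formula, Gauss's lemma and the product formula, the sum of the heights of the roots of $F$ is at most
\[
M\log(2M)+\sum_\nu h\bigl(\cM'(p_\nu)\bigr)\ll M\beta\ll\beta\deg x .\qedhere
\]
\end{proof}

\section{Slicing by curves}\label{slices}

We keep the map $x$. A \emph{slice} is an irreducible component of
\[
\{s\in V:x_2(s)=\zeta_2,\dots,x_r(s)=\zeta_r\},
\]
where $(\zeta_2,\dots,\zeta_r)$ is a general tuple of roots of unity. Slices are closed curves in $\bA^q$, and they meet any dense open subset of $V$ that is chosen in advance. If $r=1$, the only slice is $V$.

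\begin{lemma}\label{slicedeg}
Let $u\in\Qbar(V)$ satisfy $h_V(u)\asymp d^n$. After renumbering $x_1,\dots,x_r$, every slice $Z$ satisfies $h_Z(x_1)\asymp h_Z(u)\asymp d^n$.
\end{lemma}

\begin{proof}
On a suitable model of $V$, let $H$, $U$ and $A_i$ be the nef classes defined by $s$, $u$ and $x_i$. Put $N=d^n$, $A=\sum A_i$ and $A_i'=\prod_{j\ne i}A_j$. The classes $O(N)H-A_i$ are effective, and $A_1\cdots A_r\gg N^r\deg V$. Hence
\[
HA_i'\asymp N^{r-1}\deg V,\qquad A_iA_i'\asymp N^r\deg V,\qquad UA_i'\ll N^r\deg V .
\]
In particular $A^r\gg NA^{r-1}H$. By Siu's inequality \cite[Theorem~2.2.15]{La}, $A-cNH$ is big for a constant $c>0$. So $UA^{r-1}\gg N^{r-1}UH^{r-1}\gg N^r\deg V$. Since $A^{r-1}=(r-1)!\sum A_i'$, we may renumber so that $UA_1'\gg N^r\deg V$. The class $A_1'$ is that of a general fibre of $(x_2,\dots,x_r)$. The components of such a fibre all have the same degree with respect to each of $H$, $U$ and $A_1$, because those of the geometric generic fibre are Galois conjugate. Taking ratios proves the lemma.
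\end{proof}

\begin{lemma}\label{reduced}
There are polynomials $G_1,\dots,G_{q-r}$ of degree at most $q\delta$ that vanish on $V$ and have independent differentials at its general point.
\end{lemma}

\begin{proof}
We may assume that $r<q$. Let $\mathfrak a$ be an ideal sheaf on $\bP^q$, generated by forms of degree $\delta$, whose zero set has the closure of $V$ as a component. Let $c\le q$ be its log canonical threshold at the generic point of $V$. At that point the multiplier ideal $\mathcal J(\mathfrak a^c)$ is proper. It imposes vanishing to order at most one along each divisor of a log resolution, so it is the maximal ideal there. By Nadel vanishing and Castelnuovo--Mumford regularity \cite[Section 9.4]{La}, $\mathcal J(\mathfrak a^c)\otimes\mathcal O(q\delta)$ is globally generated.
\end{proof}

\begin{prop}\label{slicegenus}
The smooth projective model $X$ of a slice $Z$ has genus $O((\delta+n)\deg Z)$.
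\end{prop}

\begin{proof}
The formulas for the $f_i$ and $a_i$ extend $x_2,\dots,x_r$ to rational functions on $\bA^q$ that are regular along $Z$. Consider the vector field
\[
\xi(\varphi)=\det\frac{\partial(G_1,\dots,G_{q-r},x_2,\dots,x_r,\varphi)}{\partial(s_1,\dots,s_q)} .
\]
At a general point of $Z$ it is nonzero and tangent to $Z$. It therefore defines a nonzero derivation of the coordinate ring of $Z$, which extends to the normalization by \cite{Se}. So $\xi$ is a rational vector field on $X$ whose poles lie at infinity.

By the Nullstellensatz, the resultants of the $f_i$ and the norms of the pairs defining the $a_i$ are at least $(2+|s|)^{-O(1)}$ on $S(\C)$. In the spherical metric, the derivatives of $a_i(s)$, and those of $f_{i,s}(z)$ in $s$ and in $z$, are thus at most $(2+|s|)^{O(1)}$. By the chain rule, the derivatives of $a_{i,n}$ are at most $(2+|s|)^{O(n)}$. On $Z$ we have $|x_i|=1$ for $i\ge2$, so the same bound holds in the Euclidean metric. Hence $|\xi(s_\nu)|\le(2+|s|)^T$ on $Z$ for all $\nu$ and large $|s|$, with $T\ll\delta+n$.

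At a point $P$ of $X$ at infinity, let $e_P\ge1$ be the largest pole order of a coordinate $s_\nu$. Then $\sum e_P=\deg Z$. For that coordinate, $\xi(s_\nu)$ has a pole of order at most $Te_P$ and $ds_\nu$ has a pole. So $\xi$ has a pole of order at most $Te_P$. The divisor of $\xi$ has degree $2-2\genus(X)$, which gives $2\genus(X)-2\le T\deg Z$.
\end{proof}

\section{Preperiodic points in families}\label{conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $\kappa_i(V)=0$ for some $i\in J$. The point $a_i$ is not preperiodic on $V$, since it is unrelated to another marked point. By Baker's theorem \cite{Ba}, $(f_i,a_i)$ is conjugate over a finite extension of $\Qbar(V)$ to a constant pair, whose point is not preperiodic. Conjugacy classes in $\Rat_d\times\bP^1$ are closed, because all stabilizers are finite. So $a_i(s)$ is preperiodic for no $s\in V$, and the set in the theorem is empty. We may thus assume that $\kappa>0$.

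Let $R$ be a large number, to be chosen below; implied constants will not depend on it. It suffices to treat integers $\delta\ge R$. Let $n$ be the least integer with $d^n\ge R\delta\log\delta$, so that $n\ll\log\delta$. Put
\[
\Sigma=\{s\in V(\Qbar):\hhat(s)\le\kappa/(R\delta)\}.
\]
By Corollary~\ref{cutting}, it is enough to show that $\Sigma$ lies in a divisor of degree at most $c_3d^n\deg V$. Suppose that it does not.

Take $I$ and $x$ as in Section~\ref{fibres}. The points indexed by $I$ belong to at most $r$ classes. So some $a_{i_0}$ with $i_0\in J$ is related to none of them. Let $n_0$ be the largest integer with $d^{n_0}\kappa_{i_0}(V)\le\eta d^n/2$, and put $u=a_{i_0,n_0}$. Then $d^{n_0}\gg d^n$, and \eqref{compare} gives $d^n\ll h_V(u)\le\eta d^n$. Choose also $n'=n-O(1)$, with $n'\le n$, such that $h_V(z_{i,n'})\le\eta d^n$ for all $i$.

On $\Sigma$ we have $h(s)\ll1$ by (H1). Since $\kappa\le\kappa_{i_0}(V)\ll1$, \eqref{compare} gives
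\[
n\,h(s)+\sum_i\sum_{l\le n}h(z_{i,l}(s))+h(u(s))\ll n+\frac{d^n}{R\delta}\ll\log\delta .
\]
Apply Proposition~\ref{transfer} to $u$ and to each $z_{i,n'}$, and add the results. Every general fibre of $x$ over a tuple of roots of unity then contains a point $p$ with
\begin{equation}\label{goodpoint}
h(u(p))+\sum_ih(a_{i,n'}(p))\ll\log\delta .
\end{equation}
By \eqref{compare} and (H1), such a point satisfies $d^{n'}\hhat(p)\ll\log\delta+\hhat(p)$. Hence $\hhat(p)\ll1$ and $h(p)\ll1$.

Renumber as in Lemma~\ref{slicedeg}, and write $x_1=a_{i_1,n}$. Fix a general tuple of roots of unity $(\zeta_2,\dots,\zeta_r)$, and let $\zeta_1$ vary over the roots of unity. Some slice $Z$ then contains infinitely many of the points $p$ just found. Let $w$ be the largest integer with $d^w\le R\log\delta$. Then $w\le\min(n,n_0)$ and $d^{n-w}\asymp\delta$. Put
\[
\Phi=(f_{i_1},f_{i_0}),\qquad a=a_{i_1,n-w},\qquad b=a_{i_0,n_0-w}.
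\]
On the smooth model $X$ of $Z$, Lemma~\ref{slicedeg}, \eqref{compare} and Proposition~\ref{slicegenus} give
\[
\deg a\asymp\deg b\asymp\delta\deg Z,\qquad\genus(X)\ll\delta\deg Z,\qquad\deg\Phi\ll\deg Z .
\]
At the points $p$ we have $h(\Phi(p))\ll1$. Since $h(x_1(p))=0$ and \eqref{goodpoint} holds, the canonical heights of $a(p)$ and $b(p)$ are $\ll d^{-w}\log\delta\ll1/R$.

Take $\Delta=\min(\deg a,\deg b)$. The conditions of Theorem~\ref{curvegap} that involve $B$ hold with a constant $B$ independent of $R$. This determines $\epsilon$ and $\ell$, and we now fix $R$ so large that the conditions involving $\epsilon$ hold too. Then $(\Phi,a,b)$ maps $Z$ into $\cY_\ell$. But $a$ and $b$ are unrelated on $V$, so the preimage of $\cY_\ell$ is a proper closed subset of $V$. It does not depend on $(\zeta_2,\dots,\zeta_r)$, and so contains no slice. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{degrees}]
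Each point of $\Prep$ lies on a $\Qbar$-subvariety on which all the $a_i$ are preperiodic. By (H1) this subvariety has bounded height, so it is finite. Thus $\Prep\subset S(\Qbar)$. Expanding the equations of $\cV$ in a basis of $\C$ over $\Qbar$, we may assume that they have algebraic coefficients. We may also replace $S$ by the Zariski closure of $\Prep$. Let $\mathcal X$ be the closure of $\Prep\cap\cV$. Its components are special by Theorem~\ref{main}.

Put $\delta_0=\delta$ and $\delta_{t+1}=C\delta_t\log\delta_t$, with $C\ge2$ as in Theorem~\ref{main}. Then $\delta_t\ll\delta(\log\delta)^t$ for $t\le m$. We claim that if $Y\subset S$ is irreducible of dimension $j\ge1$ and $Y\not\subset\mathcal X$, then some polynomial of degree at most $\delta_{m-j}$ vanishes on $\Prep\cap\cV\cap Y$ but not on $Y$.

Suppose not. Then $Y\subset\cV$, since otherwise an equation of $\cV$ would do. Let $\cV_t\subset\cV$ be the zero set in $S$ of all polynomials of degree at most $\delta_t$ that vanish on $Y$. Let $V$ be a component of $\cV_t$ containing $Y$. Since $Y\not\subset\mathcal X$, the set $\Prep\cap V$ is not dense in $V$. So $\dim V\le m-1$, and $V$ is not special by Lemma~\ref{relations}. Theorem~\ref{main} gives a polynomial of degree at most $\delta_{t+1}$ that vanishes on $\Prep\cap V$ and not on $V$. If $t<m-j$, it vanishes on $Y$ by our supposition, so $V\not\subset\cV_{t+1}$. By induction, for $t\le m-j$ the components of $\cV_t$ containing $Y$ have dimension at most $m-1-t$. This is absurd for $t=m-j$, and the claim follows.

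Start with the list of components of $S$. For $j=m,\dots,1$ in turn, replace each member $Y\not\subset\mathcal X$ of dimension $j$ by the components of its intersection with the hypersurface given by the claim. Finally discard the points outside $\mathcal X$. The remaining varieties lie in $\mathcal X$ and cover $\Prep\cap\cV$, so they include all components of $\mathcal X$. By B\'ezout's theorem, those of dimension $m-c$ have total degree
\[
\ll\delta_0\delta_1\cdots\delta_{c-1}\ll\delta^c(\log\delta)^{c(c-1)/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{DAO} and Corollary~\ref{count}]
Let $\mathcal E\subset\Md$ be the exceptional locus. Every irreducible subvariety of $\Md$ is dominated, quasi-finitely, by an affine variety carrying a family with all critical points marked. By Noetherian induction, a finite disjoint union $S$ of such varieties maps quasi-finitely onto $\Md\setminus\mathcal E$ and has the form required in Section~\ref{statements}, with $m=k=2d-2$. Call this map $\varpi$.

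Condition (H2) is clear. Ingram \cite{In} proved that, outside the Latt\`es locus, an ample height on $\Md$ is at most a constant times one plus the sum of the canonical heights of the critical points. Since $\varpi$ is quasi-finite, $h(s)\ll1+h(\varpi(s))$. So (H1) holds. The set $\varpi^{-1}(\cV)$ is defined in degree $O(\delta)$. The map $\varpi$ preserves dimensions and specialness, and multiplies degrees by $O(1)$. Theorem~\ref{degrees} therefore accounts for all components not contained in $\mathcal E$. The others are components of $\cV\cap\mathcal E$. They are special, and consist of $O(\delta)$ points and of curves of bounded total degree.

By Lemma~\ref{relations}, PCF maps are dense in special subvarieties, so the components in Theorem~\ref{DAO} are the maximal special subvarieties of $\cV$. The proof of that lemma also shows that a special subvariety of positive dimension contains a special curve. This gives the corollary.
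\end{proof}

\begin{remark}\label{optimal}
The exponent in Corollary~\ref{count} is optimal. Let $m=2d-2$, $\delta\ge m$ and $b=\lfloor\delta/m\rfloor$. The grid $\{1,\dots,b\}^m\subset\bP^m$ imposes independent conditions on forms of degree $\delta$, and the forms that vanish on it have finitely many common zeros. The $b^m$-tuples with these two properties form a Zariski open set. PCF maps are dense in $\Md$, so under a finite linear projection $\Md\to\bA^m$ some tuple of PCF maps has both properties. Pulling back the forms, we obtain a finite subset of $\Md$, defined in degree $\delta$, that contains $b^m\gg\delta^{2d-2}$ PCF maps.
\end{remark}

\begin{remark}\label{optimalgap}
The order $1/\delta$ in Theorem~\ref{main} is optimal. Take $S=\bA^2$ and $a_i=s_i$, and let $f_1=f_2=f$ be a fixed non-exceptional polynomial. Let $V$ be a component of $f^n(s_1)=f^n(s_2)+1$, so that $\delta=d^n$ and $\kappa=1$. The preperiodic points of $f$ in $\C$ form an infinite bounded set, so infinitely many of them are sent outside it by $z\mapsto z+1$. By Lemma~\ref{relations}, $a_1$ and $a_2$ are unrelated on $V$. Yet $\hhat\ll1/\delta$ at the infinitely many points of $V$ where $f^n(s_2)$ is a root of unity.
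\end{remark}

\end{document}
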